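# The conjugator length function of SL_d(ℤ) is exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the conjugator length function of $\mathrm{SL}_d(\mathbb Z)$ is exponential for every $d\ge3$. The same holds for every arithmetic subgroup of a $\mathbb Q$-simple group of $\mathbb Q$-rank at least 2. The upper bound holds for all arithmetic groups and all virtually polycyclic groups, and rests on an extension of Orr's height bound for Siegel sets. The lower bound also holds for certain cocompact lattices. Hence the classical exponential bound for CAT(0) groups and biautomatic groups is sharp.

## 1. Introduction

Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. Its *conjugator length function* $\mathrm{CL}_\Gamma(n)$ is the least $\ell$ such that any conjugate elements $a,b$ with $|a|+|b|\le n$ are conjugate by an element of length at most $\ell$. Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. See [BRS] for a recent survey.

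### Previous results

*Arithmetic groups.* Grunewald and Segal [GS] proved that the orbit and conjugacy problems are decidable, so $\mathrm{CL}_\Gamma$ is recursive. As Daw and Orr note [DO], their arguments give no bound on running time or output size. There are practical algorithms for $\mathrm{GL}_d(\mathbb Z)$ [EHO], and polynomial search bounds for the equivalence of quadratic forms in at least three variables [LM]. Sale [S1, S2] took up the problem of conjugator length in higher rank lattices. For certain real hyperbolic and unipotent elements he found conjugators of linear length in the ambient Lie group, leaving the problem in the lattice open. To my knowledge, the growth of $\mathrm{CL}_{\mathrm{SL}_d(\mathbb Z)}$ was not known for any $d\ge3$.

*CAT(0) and biautomatic groups.* These satisfy $\mathrm{CL}\preceq2^n$ [BH, III.Γ.1 and III.Γ.4; GeS]. Whether this is sharp has been an open question (see [S1]).

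*Polycyclic groups.* Polynomial upper bounds are known for nilpotent groups [MMNV], and exponential ones for certain groups $\mathbb Z^a\rtimes\mathbb Z^b$ [S3].

### New results

An *arithmetic group* is a subgroup of $G(\mathbb Q)$ commensurable with $G(\mathbb Z)$, where $G$ is any linear algebraic $\mathbb Q$-group.

**Theorem A.** *Let $\Gamma$ be an arithmetic subgroup of a connected almost $\mathbb Q$-simple group of $\mathbb Q$-rank at least 2. Then $\mathrm{CL}_\Gamma(n)\simeq2^n$. In particular, this holds for $\mathrm{SL}_d(\mathbb Z)$ with $d\ge3$, for $\mathrm{Sp}_{2g}(\mathbb Z)$ with $g\ge2$, and for their finite index subgroups.*

**Theorem B.** *There are torsion-free cocompact lattices in $\mathrm{Sp}_4(\mathbb R)$ and in $\mathrm{Sp}_4(\mathbb Q_3)$ with $\mathrm{CL}(n)\simeq2^n$. Thus the exponential bound is attained by the fundamental group of a closed non-positively curved 6-manifold, and by a two-dimensional CAT(0) group that is biautomatic.*

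The upper bounds come from the fact that two points of an orbit can always be joined through points of polynomial size.

**Theorem C.** *Let $\Gamma\subset G(\mathbb Q)$ be an arithmetic group, or a virtually polycyclic subgroup of one, with a finite symmetric generating set $\Sigma$. Let $V$ be a $\mathbb Q$-representation of $G$ with a norm and a $\Gamma$-stable lattice $L$. There is a constant $c$ with the following property. If $T\ge2$, $v\in L$, $\gamma\in\Gamma$ and $\|v\|,\|\gamma v\|\le T$, then $\gamma=s_r\cdots s_1$ with $s_i\in\Sigma$ and*
$$\|s_i\cdots s_1v\|\le T^c\quad\text{for all }i.$$

**Corollary D.**

1. *In this setting, two vectors of norm at most $T$ in the same $\Gamma$-orbit are related by an element of word length at most $T^{c'}$.*
2. *For fixed $\Gamma$ and $V$, the orbit problem is decidable in deterministic linear space.*
3. *Every arithmetic group and every virtually polycyclic group satisfies $\mathrm{CL}(n)\preceq2^n$.*

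### Method

Orr [O, §3] bounds the height of a rational matrix that moves a Siegel set to meet itself. His argument has two steps. Integrality of the *leading entries* gives one-sided bounds on the diagonal parts. A multiplicative relation, the determinant, then reverses these bounds.

In §3 we run this argument in an arbitrary representation. Leading entries become lowest weight components, and the determinant is replaced by the relation among the weights of a minimal vector in the sense of Kempf and Ness [KN]. The resulting bound is uniform over all closed orbits, which is essential here. The related bound [DO, Theorem 1.1] covers the images of one fixed orbit under automorphisms of the representation. See also [U] for Hodge vectors.

In §4 we deduce Theorem C, treating non-closed orbits by induction with Kempf's optimal parabolic subgroup. The lower bound in §5 is independent of §§2–4.

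## 2. Conventions

Constants, including those implied by $\ll$, depend only on the fixed groups, representations and auxiliary choices. They never depend on $T$, $v$ or $\gamma$. A number, vector or matrix is **small** if its norm is at most $T^c$ for such a constant $c$.

The height of a rational vector or matrix is the largest absolute value of a numerator or denominator of its entries. A subspace is encoded by its orthogonal projection matrix in fixed rational coordinates.

*Definable* means first-order definable in $(\mathbb R,+,\cdot,<)$ with real algebraic parameters. Complex numbers are treated as pairs of real numbers.

**Lemma 2.1.** *Let $f$ be a definable function, and let $z$ be a rational point of small height in its domain. Then $f(z)$ is small. If $f(z)$ is rational, it has small height.*

*Proof.* We may assume that $f$ is real valued. By quantifier elimination, its graph is described by sign conditions on finitely many polynomials $P_i\in\mathbb Z[z,y]$. The number $f(z)$ is a root of some $P_i(z,\cdot)$ that is not identically zero, since otherwise all the signs would be constant near $y=f(z)$. After clearing denominators, this polynomial has small integer coefficients. Apply Cauchy's bound and the rational root theorem. ∎

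## 3. A height bound for minimal vectors

Let $G\subset\mathrm{GL}(V)$ be a connected reductive $\mathbb Q$-group. Let $P_0=NMS$ be a minimal parabolic $\mathbb Q$-subgroup. Here $N$ is its unipotent radical, $S$ is a maximal $\mathbb Q$-split torus, and $M$ is the anisotropic part of $Z_G(S)$.

By Mostow's theorem [BHC, 1.9], there is an inner product on $V_{\mathbb R}$ for which $G(\mathbb R)$ and $S(\mathbb R)$ are self-adjoint. This condition is definable, so we may choose the inner product with real algebraic coefficients. The weight spaces $V_\chi$ of $S$ are then rational and mutually orthogonal.

Let $K$ be the group of orthogonal elements of $G(\mathbb R)$, and let $\mathfrak p$ be the space of symmetric elements of its Lie algebra. Then $G(\mathbb R)=\exp(\mathfrak p)K$. Put $X=G(\mathbb R)/K$ and define
$$\|v\|_{gK}=\|g^{-1}v\|,\qquad \mathrm{Min}(v)=\{x\in X:\|v\|_x\le\|v\|_y\text{ for all }y\in X\}.$$
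Then $\|gv\|_{gx}=\|v\|_x$ and $\mathrm{Min}(gv)=g\,\mathrm{Min}(v)$.

A *Siegel set* is a set $\Omega A_tK$, where $\Omega\subset N(\mathbb R)M(\mathbb R)^+$ is compact, $t>0$, and
$$A_t=\{a\in S(\mathbb R)^+:\alpha(a)\ge t\text{ for all simple roots }\alpha\}.$$
Let $F\subset X$ be the image of $C\Omega A_tK$, where $C\subset G(\mathbb Q)$ is finite.

**Theorem 3.1.** *Let $L\subset V_{\mathbb Q}$ be a lattice. If $v\in L$, $x\in F\cap\mathrm{Min}(v)$ and $\|v\|_x\le T$, then $v$ is small.*

*Proof.* Write $x=\sigma\omega aK$ with $\sigma\in C$, $\omega=nm\in\Omega$ and $a\in A_t$. Put
$$v'=\omega^{-1}\sigma^{-1}v,\qquad y=a^{-1}v',\qquad\Psi=\{\chi:v'_\chi\ne0\}.$$
Then $\|y\|\le T$ and $v'_\chi=\chi(a)y_\chi$. Write $\chi\le\chi'$ if $\chi'-\chi$ is a sum of simple roots.

*Leading components.* Let $\chi$ be minimal in $\Psi$. Since $m$ preserves the weight spaces and $n-1$ strictly raises weights, we have $(\sigma^{-1}v)_\chi=mv'_\chi$. This is a non-zero vector of the projection of $\sigma^{-1}L$ to $V_\chi$, which is a lattice. As $m$ lies in a compact set, $\|v'_\chi\|\gg1$. Hence $\chi(a)\gg T^{-1}$. If $\chi'\ge\chi$, then $\chi'(a)\gg\chi(a)$ by the definition of $A_t$. Therefore
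$$\chi(a)\gg T^{-1}\quad\text{for all }\chi\in\Psi.\tag{1}$$

*Reversing the inequalities.* The vector $y$ has minimal length in its orbit. Differentiating $\|sy\|^2$ at $s=1$, for $s\in S(\mathbb R)$, gives
$$\sum_{\chi\in\Psi}\|y_\chi\|^2\chi=0.$$
So the rational linear system $\sum_{\chi\in\Psi} e_\chi\chi=0$ has a solution in positive real numbers, and hence one in positive integers. Fix such a solution for each of the finitely many sets $\Psi$ that occur. Then $\prod_{\chi\in\Psi}\chi(a)^{e_\chi}=1$, and (1) gives
$$\chi(a)^{e_\chi}\ll T^{\sum_{\chi'\ne\chi}e_{\chi'}}\quad\text{for all }\chi\in\Psi.$$
Thus every $v'_\chi=\chi(a)y_\chi$ is small, and so is $v=\sigma\omega v'$. ∎

## 4. The upper bound

A *path* in $\Gamma$ is a finite sequence $(\gamma_i)$ whose steps $\gamma_{i+1}\gamma_i^{-1}$ lie in a finite set depending only on the fixed data. It is **low** for $v$ if all the vectors $\gamma_iv$ are small.

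Say that $(G,\Gamma)$ has **property (P)** if the following holds for every $V$ and $L$: whenever $v\in L$, $\gamma\in\Gamma$ and $\|v\|,\|\gamma v\|\le T$, there is a low path from $1$ to $\gamma$. Writing each possible step as a word in $\Sigma$ shows that (P) implies Theorem C.

Property (P) passes to $\Gamma$ from a finite index subgroup $\Gamma'$. Indeed, write $\gamma=\delta\gamma'$ with $\gamma'\in\Gamma'$ and $\delta$ in a fixed finite set. Then $\gamma'v$ is small.

### 4.1. Unipotent normal subgroups

**Lemma 4.1.** *Let $\Gamma$ be a subgroup of an arithmetic subgroup of $G$. Let $U$ be a unipotent normal $\mathbb Q$-subgroup such that $\Gamma_U=\Gamma\cap U$ is cocompact in $U(\mathbb R)$. If $(G/U,\Gamma/\Gamma_U)$ has (P), then so does $(G,\Gamma)$.*

*Proof.* Write $U(\mathbb R)=\Omega_U\Gamma_U$ with $\Omega_U$ compact and containing $1$.

*Step 1: the case $\gamma\in\Gamma_U$.* Apply Lemma 2.1 to
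$$(v,w)\mapsto\min\{\|u\|:u\in U(\mathbb R),\ uv=w\},$$
where $\|u\|$ is measured in a faithful representation. It gives a small $u\in U(\mathbb R)$ with $uv=\gamma v$. The element $h=u^{-1}\gamma$ fixes $v$, and so does $h^s=\exp(s\log h)$.

The curve $h^s$ followed by the curve $u^sh$, for $0\le s\le1$, joins $1$ to $\gamma$ and moves $v$ through small vectors. Choose closely spaced points on it and write them as $\omega_i\gamma_i$, with $\omega_i\in\Omega_U$, $\gamma_i\in\Gamma_U$, and $\omega_i=1$ at both ends. The steps of $(\gamma_i)$ lie in a fixed compact set, hence in a fixed finite set. So $(\gamma_i)$ is a low path.

*Step 2: encoding the $U$-orbits.* The orbits of $U(\mathbb C)$ in $V_{\mathbb C}$ are closed, by the Kostant–Rosenlicht theorem. They are images of an affine space under polynomial maps of bounded degree, so they have bounded degree. Hence there is $b$ such that each orbit $U(\mathbb C)x$ is the zero set of
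$$I(x)=\{f\in\mathbb C[V]_{\le b}:f|_{U(\mathbb C)x}=0\}.$$
The line $\ell(x)=\bigwedge^{\rm top}I(x)$ determines the orbit. We have $\ell(gx)=g\ell(x)$ for $g\in G$, because $U$ is normal. Being unipotent, $U$ acts trivially on $\ell(x)$. So for $w\in L$, the line $\ell(w)$ is a rational line in the $G/U$-representation
$$W=\Big(\bigwedge\nolimits^\bullet\mathbb Q[V]_{\le b}\Big)^U.$$
Fix a $\Gamma$-stable lattice in $W$, and let $\pi(w)$ be a primitive vector of $\ell(w)$. Then $\pi(\delta w)=\pm\delta\pi(w)$ for $\delta\in\Gamma$. If $w$ is small, then $\pi(w)$ is small by Lemma 2.1.

Conversely, suppose that $\pi(w)$ is small. Apply Lemma 2.1 to
$$z\mapsto\min\{\|x\|:x\in V_{\mathbb R},\ \ell(x)=\mathbb Cz\}.$$
It gives a small real vector in $U(\mathbb C)w$. This vector lies in $U(\mathbb R)w$, because the stabiliser of $w$ in $U$ is unipotent and so has trivial Galois cohomology. Since $U(\mathbb R)=\Omega_U\Gamma_U$, the orbit $\Gamma_Uw$ contains a small vector.

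*Step 3: lifting.* Take a path in $\Gamma/\Gamma_U$ from $1$ to the image of $\gamma$ that is low for $\pi(v)$. We may assume that it has at least one step. By Step 2 we can lift its terms to elements $\gamma_i\in\Gamma$ with $\gamma_iv$ small, starting at $1$ and ending at $\gamma$. Then $\gamma_{i+1}=u_is_i\gamma_i$, with $u_i\in\Gamma_U$ and $s_i$ in a fixed finite set. Both $s_i\gamma_iv$ and $u_is_i\gamma_iv$ are small. So Step 1 joins $s_i\gamma_i$ to $\gamma_{i+1}$ by a low path, with constants independent of $i$. ∎

### 4.2. Reductive groups

In this subsection $G$ is connected and reductive with no non-trivial $\mathbb Q$-character, and $\Gamma$ is arithmetic. Adding a summand, we may assume that $V$ is faithful. Then $G\subset\mathrm{SL}(V)$, so inverses of small elements are small. We use the notation of §3 and coordinates from a basis of $L$.

We need the following facts from reduction theory [B, 8.7, 13.1, 15.4, 15.6].

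- We can choose $F$ so that it contains the base point $o=K$ and the $\Gamma$-translates of its interior cover $X$.
- The set $\{\delta\in\Gamma:\delta F\cap F\neq\emptyset\}$ is finite.
- $G(\mathbb Q)=\Gamma C'P_0(\mathbb Q)$ for a finite set $C'\subset G(\mathbb Q)$.
- Let $P_0^1\subset P_0(\mathbb R)$ be the subgroup on which all $\mathbb Q$-characters have absolute value 1. Then $P_0(\mathbb R)=P_0^1S(\mathbb R)^+$, and arithmetic subgroups of $P_0$ are cocompact in $P_0^1$.

Subdividing a curve into pieces that each lie in a translate of $F$ gives the following.

(∗) *Let $x:[0,1]\to X$ be continuous, and let $\delta,\delta'\in\Gamma$ satisfy $\delta x(0),\delta'x(1)\in F$. Then there are a path $(\gamma_i)$ from $\delta$ to $\delta'$ and points $x_i$ on the curve with $\gamma_ix_i\in F$.*

**Lemma 4.2.** *(a) If $g\in G(\mathbb R)$ is small, $\delta\in\Gamma$ and $\delta gK\in F$, then $\delta$ is small.*

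*(b) If $\delta\in\Gamma$ is small, $\beta\in\Gamma$ and $\beta v$ is small, then there is a low path from $\beta$ to $\delta\beta$.*

*Proof.* (a) Write $\delta g=\sigma\omega ak$ as in the definition of $F$. Let $e$ be a rational vector spanning $\bigwedge^{\rm top}\mathrm{Lie}\,N$ in the exterior algebra of $\mathrm{Lie}\,G$. Its weight $\chi_N$ is a combination of all the simple roots with positive coefficients. We have
$$\|g^{-1}\delta^{-1}\sigma e\|=\|k^{-1}a^{-1}\omega^{-1}e\|\ll\chi_N(a)^{-1}.$$
The vector $\delta^{-1}\sigma e$ is non-zero and lies in a fixed lattice. As $g$ is small, $\chi_N(a)$ is small. Since $\alpha(a)\ge t$ for every simple root $\alpha$, all the numbers $\alpha(a)^{\pm1}$ are small. The simple roots span $X^*(S)\otimes\mathbb Q$, because $G$ has no non-trivial $\mathbb Q$-character. So $a$ is small, and hence so is $\delta$.

(b) Write $\delta^{-1}\in\exp(\xi)K$ with $\xi\in\mathfrak p$. The elements $\exp(s\xi)$, $0\le s\le1$, are small. Applying (∗) and (a) to the curve $\exp(s\xi)K$ gives a path of small elements from $1$ to $\delta$. Multiply it on the right by $\beta$. ∎

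**Lemma 4.3.** *Suppose that $\|v\|,\|\gamma v\|\le T$ and that $G(\mathbb C)v$ is closed. Then there is a low path from $1$ to $\gamma$.*

*Proof.* The orbit $G(\mathbb R)v$ is open and closed in $G(\mathbb C)v\cap V_{\mathbb R}$, so $\mathrm{Min}(v)\neq\emptyset$. For $\xi\in\mathfrak p$, the function $s\mapsto\|\exp(-s\xi)g^{-1}v\|^2$ is a non-negative combination of exponentials, hence convex. So $\mathrm{Min}(v)$ is geodesically convex.

Apply Lemma 2.1 to $w\mapsto\min\{\|g\|:gK\in\mathrm{Min}(w)\}$. It gives points $x\in\mathrm{Min}(v)$ and $x'\in\mathrm{Min}(\gamma v)$ represented by small elements. Choose $\delta,\delta'\in\Gamma$ with $\delta x,\delta'x'\in F$. They are small by Lemma 4.2(a).

Apply (∗) to the geodesic from $x$ to $\gamma^{-1}x'$, which lies in $\mathrm{Min}(v)$. We obtain a path $(\gamma_i)$ from $\delta$ to $\delta'\gamma$ with
$$\gamma_ix_i\in F\cap\mathrm{Min}(\gamma_iv),\qquad\|\gamma_iv\|_{\gamma_ix_i}=\|v\|_{x_i}\le\|v\|\le T.$$
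By Theorem 3.1 this path is low. Lemma 4.2(b) joins $1$ to $\delta$, and $\delta'\gamma$ to $\gamma$. ∎

**Lemma 4.4.** *To each $v\in L$ with non-closed orbit one can attach a proper parabolic $\mathbb Q$-subgroup $P(v)$ such that $P(\gamma v)=\gamma P(v)\gamma^{-1}$, and $\mathrm{Lie}\,P(v)$ has small height when $v$ is small.*

*Proof.* Let $r=\dim G(\mathbb C)v$, which takes finitely many values. Consider the equivariant polynomial map
$$f:V\to\mathrm{Hom}\Big(\bigwedge\nolimits^r\mathrm{Lie}\,G,\bigwedge\nolimits^rV\Big),\qquad f(w)=\bigwedge\nolimits^r(\xi\mapsto\xi w).$$
We have $f(v)\ne0$, and $f$ vanishes on the boundary of the orbit, which is non-empty.

For a cocharacter $\lambda$ of $G_{\mathbb C}$, let $\|\lambda\|^2$ be the sum of the squares of its weights on $V$. Let $\mu(w,\lambda)$ be the least weight of $\lambda$ occurring in a vector $w$. Call an indivisible $\lambda$ *optimal* if it maximises $\mu(f(v),\lambda)/\|\lambda\|$ subject to $\mu(v,\lambda)\ge0$. Kempf [K, Lemma 3.2, Theorems 3.4 and 4.2] proves:

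- optimal cocharacters exist, and one of them is defined over $\mathbb Q$;
- they all define the same parabolic subgroup, which we call $P(v)$;
- each maximal torus contains at most one of them.

Equivariance is clear. The subgroup $P(v)$ is proper, because $G$ has no non-trivial central $\mathbb Q$-cocharacter.

Fix a maximal torus $D$ defined over $\mathbb Q$. A cocharacter that is optimal for $v$ is conjugate to a cocharacter $\lambda$ of $D$ that is optimal for some $gv$. By uniqueness, $\lambda$ is determined by the sets of $D$-weights occurring in $gv$ and in $f(gv)$. So $\lambda$ belongs to a finite list $\lambda_1,\dots,\lambda_s$ independent of $v$. The statement "$g\lambda_ig^{-1}$ is optimal for $v$" is therefore first-order, since it suffices to compare with the conjugates of $\lambda_1,\dots,\lambda_s$. Thus $v\mapsto\mathrm{Lie}\,P(v)$ is given by a definable function, and Lemma 2.1 applies. ∎

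**Lemma 4.5.** *There is a finite set $\mathcal P$ of parabolic $\mathbb Q$-subgroups, pairwise non-conjugate under $\Gamma$, with the following property. If $P$ is a parabolic $\mathbb Q$-subgroup whose Lie algebra has small height, then $\delta P\delta^{-1}\in\mathcal P$ for some small $\delta\in\Gamma$.*

*Proof.* The group $P$ is $G(\mathbb Q)$-conjugate to one of the finitely many parabolic $\mathbb Q$-subgroups $Q\supset P_0$. Let $N^-$ be the unipotent radical of a $\mathbb Q$-parabolic opposite to $Q$. It embeds in $G/Q$ as a Zariski open set. By Noetherianity, finitely many translates $g_jN^-$ with $g_j\in G(\mathbb Q)$ cover the image of $G(\mathbb Q)$. So $P=gQg^{-1}$ with $g=g_ju$, where $u\in N^-(\mathbb Q)$ is determined by $P$ and $j$. By Lemma 2.1, $g$ has small height.

Write $g=\delta_1\sigma b$ with $\delta_1\in\Gamma$, $\sigma\in C'$ and $b\in P_0(\mathbb Q)$. The entries of $b=\sigma^{-1}\delta_1^{-1}g$ have small denominators. If $\chi$ is a fixed $\mathbb Q$-character of $P_0$, then $\chi$ and $\chi^{-1}$ are polynomials in the matrix entries. So $\chi(b)$ and $\chi(b)^{-1}$ have small denominators, which means that $\chi(b)$ has small height. Hence $b=b_1a$ with $b_1\in P_0^1$ and $a\in S(\mathbb R)^+$ small.

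By cocompactness, $b_1=\sigma^{-1}\delta_2\sigma\omega$ with $\delta_2\in\Gamma$ and $\omega$ in a fixed compact subset of $P_0^1$. Then $\delta=(\delta_1\delta_2)^{-1}=\sigma\omega ag^{-1}$ is small, and $\delta P\delta^{-1}=\sigma Q\sigma^{-1}$. Let $\mathcal P$ contain one representative of each $\Gamma$-class among these finitely many groups, and adjust $\delta$ by one of finitely many elements. ∎

### 4.3. Proof of Theorem C for arithmetic groups

We prove (P) by induction on $\dim G$, the case of dimension 0 being trivial. Passing to finite index, we may assume that $G$ is connected.

If the unipotent radical $U$ is non-trivial, then $\Gamma\cap U$ is cocompact in $U(\mathbb R)$, and the image of $\Gamma$ in $G/U$ is arithmetic [PR, Theorem 4.1]. Apply Lemma 4.1 and induction.

If $G$ has a non-trivial $\mathbb Q$-character $\chi$, then $\chi(\Gamma)\subset\{\pm1\}$. Apply induction to $\ker\chi$.

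Otherwise we are in the setting of §4.2, and Lemma 4.3 treats closed orbits. Suppose that the orbit of $v$ is not closed. Lemmas 4.4 and 4.5 give small $\delta,\delta'\in\Gamma$ that conjugate $P(v)$ and $P(\gamma v)$ into $\mathcal P$. These two parabolics are $\Gamma$-conjugate, so they are sent to the same proper subgroup $P\in\mathcal P$. Thus $\delta'\gamma\delta^{-1}$ normalises $P$, and so lies in $\Gamma\cap P$.

This element maps the small vector $\delta v$ to the small vector $\delta'\gamma v$. By induction for $(P,\Gamma\cap P)$, there is a path from $1$ to $\delta'\gamma\delta^{-1}$ that is low for $\delta v$. The constants are uniform because $\mathcal P$ is finite. Multiplying on the right by $\delta$ gives a path from $\delta$ to $\delta'\gamma$ that is low for $v$. Lemma 4.2(b) completes it to a low path from $1$ to $\gamma$. ∎

### 4.4. Proof of Theorem C for virtually polycyclic groups

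Passing to finite index and to the Zariski closure, we may assume that $G$ is connected and solvable, and that $\Gamma$ is Zariski dense. Then $U=[G,G]$ is unipotent. The discrete group $\Gamma\cap U$ contains $[\Gamma,\Gamma]$, so it is Zariski dense in $U$, hence cocompact in $U(\mathbb R)$ [R, Theorem 2.1]. By Lemma 4.1 we may therefore assume that $G$ is commutative. It is then the product of a torus $D$ and a unipotent group.

Passing to finite index again, $\Gamma=e(\mathbb Z^r)$ for a continuous homomorphism $e:\mathbb R^r\to G(\mathbb R)^+$. Let $\gamma=e(\xi)$, and let $e(t\xi)=s_tu_t$ be the Jordan decomposition. Decompose $v=\sum v_\chi$ under $D_{\mathbb C}$.

The stabiliser of $v$ contains the semisimple and unipotent parts of its elements. So the numbers $|\chi(s_1)|$ with $v_\chi\ne0$, and the number $\max_{0\le t\le1}\|\exp(t\log u_1)v\|$, depend only on the pair $(v,\gamma v)$. They are definable functions of this pair, so they are small by Lemma 2.1.

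Since $|\chi(s_t)|=|\chi(s_1)|^t$ and $u_t=\exp(t\log u_1)$, the vector $e(t\xi)v=\sum\chi(s_t)(u_tv)_\chi$ is small for $0\le t\le1$. Approximating the segment $[0,\xi]$ by points of $\mathbb Z^r$ gives a low path. ∎

### 4.5. Proof of Corollary D

Consider the graph whose vertices are the vectors $w\in L$ with $\|w\|\le T^c$, and whose edges join $w$ to $sw$ for $s\in\Sigma$. It has at most $T^{c'}$ vertices. By Theorem C, two vectors of norm at most $T$ lie in the same orbit if and only if they lie in the same component. Taking a shortest path proves (1).

For inputs with $\ell$ bits, the graph has $2^{O(\ell)}$ vertices, and adjacency is computable in space $O(\ell)$. Undirected connectivity is decidable in space logarithmic in the number of vertices [Re]. This proves (2).

For (3), realise $\Gamma$ in $\mathrm{GL}_N(\mathbb Z)$, using the Auslander–Swan theorem in the virtually polycyclic case. Let $\Gamma$ act on $M_N(\mathbb Z)$ by conjugation. Elements of length at most $n$ have norm $2^{O(n)}$, so (1) applies. ∎

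## 5. The lower bound

We use four groups $H$. Each is defined over a number field $k$ and has a subgroup $\Lambda$ of points over a ring $R$ of $\mathcal S$-integers, where $\mathcal S$ is a finite set of places containing the archimedean ones.

**(I)** $k=\mathbb Q$, $R=\mathbb Z$, $H=\mathrm{SL}_3$ and $\Lambda=\mathrm{SL}_3(\mathbb Z)$.

In the other cases $B$ is a quaternion algebra over $k$ with an $R$-order $\mathcal O$. We put $H=\{g\in M_2(B):\bar g^{\,t}g=1\}$, which is a $k$-form of $\mathrm{Sp}_4$, and $\Lambda=H(k)\cap M_2(\mathcal O)$.

**(II)** $R=\mathbb Z$ and $\mathcal O=M_2(\mathbb Z)$, so that $\Lambda=\mathrm{Sp}_4(\mathbb Z)$.

**(III)** $R=\mathbb Z[\sqrt2]$ and $B=(-1,\sqrt2)_{\mathbb Q(\sqrt2)}$.

**(IV)** $R=\mathbb Z[1/3]$ and $B=(-1,-1)_{\mathbb Q}$.

In (III) and (IV), $B$ is a division algebra and $H$ is compact at one real place. So $\Lambda$ is a cocompact lattice in $\mathrm{Sp}_4(\mathbb R)$ or in $\mathrm{Sp}_4(\mathbb Q_3)$, respectively. Likewise, the norm one group $\Delta$ of $\mathcal O$ is a cocompact lattice in $\mathrm{SL}_2(\mathbb R)$ or $\mathrm{SL}_2(\mathbb Q_3)$, and so has exponential growth.

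**Theorem 5.1.** *In each case, let $\rho:H\to\mathrm{GL}_N$ be a non-trivial $k$-representation. Let $\Gamma\subset\mathrm{GL}_N(R)$ be a finitely generated group containing $\rho(\Lambda_1)$, where $\Lambda_1$ has finite index in $\Lambda$. Then $\mathrm{CL}_\Gamma(n)\succeq2^n$.*

The idea is to produce exponentially many short conjugate elements, and to attach an algebraic unit to each conjugator. A $p$-adic congruence forces these units to be distinct. But the number of units grows only polynomially with the logarithmic height.

Let $\mathrm{ht}$ denote the logarithmic Weil height. For a matrix $g$, it is the height of the tuple of entries of $g$ and $g^{-1}$. Then $\mathrm{ht}(gg')\le \mathrm{ht}(g)+\mathrm{ht}(g')+O(1)$, and the eigenvalues of $g$ have height $O(1+\mathrm{ht}(g))$. We also have
$$|g|_\Lambda\ll1+\mathrm{ht}(g)\qquad(g\in\Lambda).\tag{2}$$
In (I) and (II) this is the theorem of Lubotzky, Mozes and Raghunathan [LMR] that irreducible higher rank lattices are undistorted. In (III) and (IV) it is the Švarc–Milnor lemma.

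Below we choose a place $\wp\notin\mathcal S$ with $k_\wp=\mathbb Q_p$, and with $\mathcal O_\wp\cong M_2(\mathbb Z_p)$ in the quaternionic cases. Over $\mathbb Q_p$, the group $H$ is then $\mathrm{SL}_3$ or the symplectic group of the sum of two standard symplectic planes. Let $D$ be its diagonal torus and put $\mathcal C=H(\mathbb Z_p)$. Let $\alpha$ be the root
$$\mathrm{diag}(x_1,x_2,x_3)\mapsto x_1/x_2,\qquad\text{respectively}\qquad\mathrm{diag}(x_1,x_1^{-1},x_2,x_2^{-1})\mapsto x_1/x_2.$$

### 5.1. Commuting pairs

**Lemma 5.2.** *There are such a place $\wp$ and an element $\theta\in\mathbb Z_p^\times$ of infinite order with the following property. For each $q=p^m$, $m\ge1$, there are commuting elements $\varepsilon,\eta\in\Lambda$ and an element $\kappa\in\mathcal C$ such that:*

1. *$\mathrm{ht}(\varepsilon)\ll m$;*
2. *$\tilde\varepsilon=\kappa^{-1}\varepsilon\kappa$ and $\tilde\eta=\kappa^{-1}\eta\kappa$ lie in $D(\mathbb Z_p)$, with $\alpha(\tilde\varepsilon)\equiv1$ and $\alpha(\tilde\eta)\equiv\theta \pmod q$;*
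3. *for each fixed non-trivial character $\chi$ of $D$, we have $\chi(\tilde\varepsilon)\ne1$ when $m$ is large;*
4. *the entries of $\tilde\varepsilon$ generate over $k$ a field $E$ with $[E:\mathbb Q]\le8$.*

*Proof in case (I).* We use Shanks's simplest cubics [Sh],
$$f_t(x)=x^3-tx^2-(t+3)x-1.$$
(Suborders of cubic fields with explicit units are used to vary the shape of unit lattices in [DGL].)

Take $p=11$. Let $\phi\in\mathbb Z_{11}$ satisfy $\phi^2=\phi+1$ and $\phi\equiv4\pmod{11}$. Choose an integer $t\equiv\phi-2\pmod q$ with $0\le t<q$. Let $Z$ be the companion matrix of $f_t$, and put
$$\varepsilon=Z^2,\qquad\eta=-(1+Z).$$
Both have determinant 1, since $f_t(0)=-1$ and $f_t(-1)=1$. Parts 1 and 4 are clear.

Since $\phi^2\equiv t+3$ and $(\phi-2)\phi^2=-1$, we have
$$f_t(x)\equiv(x-\phi)(x+\phi)(x-\phi+2)\pmod q.$$
The roots modulo 11 are $4,7,2$, which are distinct. By Hensel's lemma, $f_t$ has roots $x_1,x_2,x_3\in\mathbb Z_{11}$ with $x_1\equiv\phi$ and $x_2\equiv-\phi \pmod q$, and some $\kappa\in\mathrm{SL}_3(\mathbb Z_{11})$ diagonalises $Z$. Part 2 follows with $\theta=(1+\phi)/(1-\phi)=-\phi^3$.

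For part 3, note that $f_t$ is irreducible over $\mathbb Q$, since $f_t(\pm1)\neq0$. So its Galois group contains a 3-cycle. The lattice of relations $\{a\in\mathbb Z^3:\prod x_i^{a_i}=1\}$ contains $(1,1,1)$ and is stable under this cycle, which acts irreducibly on $\mathbb Q^3/\mathbb Q(1,1,1)$. A relation outside $\mathbb Z(1,1,1)$ would thus force the lattice to have rank 3. Then $x_1$ would be a root of unity of degree 3, and none exists.

*Proof in cases (II)–(IV).* In (II) put $\Delta=\mathrm{SL}_2(\mathbb Z)$ and $b=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Otherwise let $b\in\Delta$ be any element of infinite order. In all cases $\mathrm{tr}\,b\ne0,\pm2$. Take $\wp$ above a large prime $p$ that splits completely in the field generated over $k$ by the eigenvalues $\lambda^{\pm1}$ of $b$. These eigenvalues lie in $\mathbb Z_p$ and are distinct modulo $p$.

We claim that there is $w\in\Delta$ with
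$$w\equiv1 \pmod{q\mathcal O_\wp},\qquad\mathrm{ht}(w)\ll m,\qquad\mathrm{tr}(bw)\ne\mathrm{tr}\,b.$$
In (II), take $w=\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$. Otherwise, a ball of radius $O(m)$ in $\Delta$ has more than $q^4$ elements, so two of them are congruent. Their quotient $w\neq1$ has the first two properties. As $B$ is a division algebra, $\mathrm{tr}\,w\ne2$. The identity $\mathrm{tr}(bw)+\mathrm{tr}(bw^{-1})=\mathrm{tr}(b)\,\mathrm{tr}(w)$ then shows that $w$ or $w^{-1}$ has the third property.

Put $\varepsilon=\mathrm{diag}(bw,b)$ and $\eta=\mathrm{diag}(1,b)$. Both $b$ and $bw$ can be diagonalised by elements of $\mathrm{SL}_2(\mathbb Z_p)$. The element $bw$ has an eigenvalue $\lambda_m\equiv\lambda\pmod q$ with $\lambda_m\ne\lambda$. This gives parts 1, 2 and 4, with $\theta=\lambda^{-1}$.

For part 3, suppose that $\lambda_m^{a}\lambda^{a'}=1$ for a fixed pair $(a,a')\ne(0,0)$. Then $a\ne0$, because $\lambda$ has infinite order. So $\lambda_m$ lies in a fixed finite set. This fails for large $m$, because $\lambda_m\to\lambda$ in $\mathbb Z_p$ and $\lambda_m\neq\lambda$. ∎

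### 5.2. Proof of Theorem 5.1

We may assume that $\Lambda_1$ is normal in $\Lambda$, of index $e$. Let $m$ be large, and take $\varepsilon,\eta,\kappa$ from Lemma 5.2. All constants below are independent of $m$ and of the indices $i,j$.

**Step 1: many short conjugate elements.** Define $\Lambda'$ like $\Lambda$, using $(\mathcal S\cup\{\wp\})$-integers. Then $\Lambda=\Lambda'\cap\mathcal C$. The group $H$ is simply connected, absolutely almost simple, and non-compact at a place of $\mathcal S$. So $\Lambda'$ is dense in $H(\mathbb Q_p)$ by strong approximation [PR, Theorem 7.12].

Let $u(x)=\exp(xX_\alpha)$ be the standard root subgroup, so that $u(\mathbb Z_p)\subset\mathcal C$. Put $\tau=\alpha^\vee(p)$ and $\Xi=\mathcal C\{1,\tau,\tau^{-1}\}\mathcal C$. By compactness and density, $\Xi=\Sigma_0\mathcal C$ for a finite set $\Sigma_0\subset\Lambda'$. Since $\mathcal C\Xi=\Xi$, we have $\Xi^{2m}=\Sigma_0^{2m}\mathcal C$.

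For $j\ge0$ put $r_j=\alpha(\tilde\eta)^j$. Then $\kappa u(r_j/q)=\kappa\tau^{-m}u(r_jq)\tau^m$ lies in $\Xi^{2m}$. So there is $g_j\in\Lambda'$ with
$$g_j\mathcal C=\kappa\,u(r_j/q)\,\mathcal C,\qquad\mathrm{ht}(g_j)\ll m.\tag{3}$$

For $s\in D(\mathbb Z_p)$ we have $s\,u(x)\mathcal C=u(\alpha(s)x)\mathcal C$. Since $\alpha(\tilde\varepsilon)\equiv1\pmod q$, this gives $\varepsilon g_j\mathcal C=g_j\mathcal C$. It also gives $\eta^{j-i}g_i\mathcal C=g_j\mathcal C$. Hence the elements
$$a_j=g_j^{-1}\varepsilon g_j,\qquad\gamma_{ji}=g_j^{-1}\eta^{j-i}g_i$$
lie in $\Lambda$. They satisfy $\gamma_{ji}a_i\gamma_{ji}^{-1}=a_j$ and $\gamma_{ji}=\gamma_{j0}\gamma_{i0}^{-1}$.

By (2) and (3), the elements $A_j=\rho(a_j^e)\in\Gamma$ have word length at most $c_1m$ for some integer constant $c_1$. Put $\ell=\mathrm{CL}_\Gamma(2c_1m)$.

Suppose that $\gamma_{ji}\in\Lambda_1$. Then $A_i$ and $A_j$ are conjugate in $\Gamma$. Choose $\beta\in\Gamma$ with $\beta A_i\beta^{-1}=A_j$ and $|\beta|\le\ell$. The matrix
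$$z=\rho(g_j)\,\beta\,\rho(g_i)^{-1}\in\mathrm{GL}_N(k)$$
commutes with $\rho(\varepsilon)^e$, and $\mathrm{ht}(z)\ll m+\ell$.

**Step 2: a unit attached to $\beta$.** Let $V_\chi$ be the weight spaces of $D$ in $\mathbb Q_p^N$. By part 3 of Lemma 5.2, they are exactly the eigenspaces of $\rho(\tilde\varepsilon)^e$. So $\tilde z=\rho(\kappa)^{-1}z\rho(\kappa)$ preserves each of them.

Put $Y=d\rho(X_\alpha)$. Since $\rho$ is non-trivial, we can fix a weight $\chi$ with $\nu=\langle\chi,\alpha^\vee\rangle>0$. Let $\chi'=\chi-\nu\alpha$. By the representation theory of $\mathfrak{sl}_2$, the map $Y^\nu:V_{\chi'}\to V_\chi$ is an isomorphism. Put $d=\dim V_\chi$ and
$$\psi=\frac{\det(\tilde z\mid V_\chi)}{\det(\tilde z\mid V_{\chi'})}.$$

The eigenspaces of $\rho(\varepsilon)^e$ are defined over $E$, so $\psi\in E$. As $\psi$ is a quotient of products of eigenvalues of $z$, we have $\mathrm{ht}(\psi)\ll m+\ell$. Moreover,
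$$z=\rho(\eta)^{j-i}\cdot\rho(g_i)\big(\rho(\gamma_{ji})^{-1}\beta\big)\rho(g_i)^{-1}.$$
Both factors commute with $\rho(\varepsilon)^e$. The first has a power in $\mathrm{GL}_N(R)$, and the second is conjugate to an element of $\mathrm{GL}_N(R)$. So their eigenvalues are $\mathcal S$-units, and $\psi$ is an $\mathcal S$-unit of $E$.

**Step 3: a congruence.** By (3), the matrix
$$y=\exp(-r_jY/q)\,\tilde z\,\exp(r_iY/q)$$
lies in $\rho(\mathcal C)\beta\rho(\mathcal C)$. As $\beta\in\mathrm{GL}_N(\mathbb Z_p)$, both $y$ and $y^{-1}$ are $p$-adically bounded. So are their weight components for the conjugation action of $D$.

The components of weight $0$ of $y$ and $y^{-1}$ are $\tilde z$ and $\tilde z^{-1}$. The component of weight $\alpha$ of $y$ is $(r_i\tilde zY-r_jY\tilde z)/q$. Write $O_p(q)$ for $q$ times a $p$-adically bounded quantity. We obtain
$$\tilde zY\tilde z^{-1}=(r_j/r_i)Y+O_p(q),\qquad\text{hence}\qquad\tilde zY^\nu\tilde z^{-1}=(r_j/r_i)^\nu Y^\nu+O_p(q).$$
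Take determinants of the blocks $V_{\chi'}\to V_\chi$ in fixed bases, and divide by the fixed non-zero determinant of $Y^\nu$. This gives
$$\psi\equiv\theta^{\nu d(j-i)}\pmod{p^{m-m_0}}\tag{4}$$
for a constant $m_0$.

**Step 4: counting.** Let $J$ be the order of $\theta^{\nu d}$ modulo $p^{m-m_0}$. An element of infinite order in $\mathbb Z_p^\times$ topologically generates an open subgroup, so $J\gg p^m$.

At least $J/e$ of the indices $0\le j<J$ have $\gamma_{j0}$ in the same coset of $\Lambda_1$. Fix one such index $i$, and let $j$ run over all of them. Then $\gamma_{ji}\in\Lambda_1$. By Step 2 and (4), we obtain at least $J/e$ distinct $\mathcal S$-units of $E$, each of height $O(m+\ell)$.

Map each of them to the vector $(\log|\psi|_w)_w$, where $w$ runs over the places of $E$ above $\mathcal S$. There are at most $s=8|\mathcal S|$ such places. The images lie in a cube of side $O(m+\ell)$. If two images lie in the same unit cube, the quotient of the two units has bounded height and degree at most 8. By Northcott's theorem there are $O(1)$ such numbers, independently of $E$. Therefore
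$$p^m\ll(m+\ell)^s.$$
So $\mathrm{CL}_\Gamma(2c_1m)\gg p^{m/s}$ for all large $m$. Since $\mathrm{CL}_\Gamma$ is non-decreasing, the theorem follows. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem A.* The upper bound is Corollary D. An almost $\mathbb Q$-simple group $G$ of $\mathbb Q$-rank at least 2 contains a split $\mathbb Q$-subgroup of type $A_2$ or $B_2$ [M, Proposition I.1.6.2]. So there is a non-trivial $\mathbb Q$-homomorphism $\rho:H\to G$ with $H=\mathrm{SL}_3$ or $\mathrm{Sp}_4$. It maps a finite index subgroup of $H(\mathbb Z)$ into $\Gamma$. Embed $G$ in $\mathrm{GL}_N$ so that $\Gamma\subset\mathrm{GL}_N(\mathbb Z)$, and apply Theorem 5.1 in case (I) or (II). ∎

*Proof of Theorem B.* Let $\Gamma$ be a torsion-free finite index subgroup of $\Lambda$ in case (III) or (IV). The action on $\mathcal O^2\cong R^8$ embeds $\Gamma$ in $\mathrm{GL}_8(R)$, so Theorem 5.1 gives the lower bound.

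The group $\Gamma$ acts freely, properly and cocompactly on a CAT(0) space. In (III) this is the 6-dimensional symmetric space of $\mathrm{Sp}_4(\mathbb R)$. In (IV) it is the Bruhat–Tits building of $\mathrm{Sp}_4(\mathbb Q_3)$, of type $\tilde C_2$. The upper bound is therefore the classical one [BH]. In (IV) the action preserves types, and groups acting in this way on such a building are biautomatic [N, Sw]. ∎

**Remarks.** The exponential bound is also attained by a polycyclic group. Let $\mathbb Z^2$ act on $\mathbb Z^2\oplus\mathbb Z^2$ by $(x,y)\mapsto(Ax,Ay)$ and $(x,y)\mapsto(x,y+x)$, where $A\in\mathrm{SL}_2(\mathbb Z)$ is hyperbolic. Fix $x\neq0$. In the semidirect product, $(x,0)$ and $(x,jx)$ have length $O(\log j)$, but every conjugator projects to $(0,j)\in\mathbb Z^2$.

We have not made the constants explicit. For the higher rank lattices not covered by Theorem 5.1, such as Hilbert modular groups, we prove only the upper bound.
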